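\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Branching increments and stochastic heat equations\\ with degenerate noise and measurable drift}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Stochastic heat equations with different drifts are coupled through one time--space noise, in such a way that their increments branch and receive immigration. We estimate the size of the set on which an increment is positive. This gives existence and uniqueness in law for the equations with super-Brownian noise and with Wright--Fisher noise, for every bounded Borel drift that does not point outwards at the boundary. Barnes, Mytnik and Sun (2024) and Mytnik and Weinberger (2025) obtained this for special classes of drifts by duality. For the noise coefficient $z^\gamma$ with $3/4<\gamma<1$, we show that the critical H\"older exponent of the drift is $4\gamma-3$.
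\end{abstract}

\section{Introduction}

The density of a population that diffuses and reproduces at random on the line is described by a stochastic heat equation
\begin{equation}\label{1.1}
\partial_tX_t(x)=\tfrac12\partial_x^2X_t(x)+b(t,x,X_t(x))+\sigma(X_t(x))\dot W_0(t,x),
\end{equation}
where $\dot W_0$ is a space--time white noise and $X$ takes values in an interval $I$. There are two classical cases. The \emph{super-Brownian noise} $\sigma(z)=\sqrt z$ on $I=[0,\infty)$ was derived by Konno and Shiga (1988) and Reimers (1989). The \emph{Wright--Fisher noise} $\sigma(z)=\sqrt{z(1-z)}$ on $I=[0,1]$ comes from the stepping stone model; see Shiga (1988). We call the drift \emph{admissible} if it is a bounded Borel function satisfying
\begin{equation}\label{1.2}
b(t,x,0)\ge0,\qquad\text{and}\qquad b(t,x,1)\le0\ \text{ when }I=[0,1].
\end{equation}

A nondegenerate noise makes (\ref{1.1}) well posed for measurable drifts; see Gy\"ongy and Pardoux (1993) and Bally, Gy\"ongy and Pardoux (1994). The two noises above vanish on the boundary of $I$, and the solutions spend positive time--space measure there. It is natural to ask whether they still give uniqueness for every admissible drift. The answer is negative without the space variable, since $dz_t=1_{\{z_t>0\}}dt+\sqrt{z_t}\,dB_t$ has a zero and a nonzero solution from the origin. With the space variable the question concerns uniqueness in law. Indeed, pathwise uniqueness fails for super-Brownian motion with immigration by Chen (2015), and also without immigration by the recent preprint arXiv:2612.17220.

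The known answers rest on two methods. The Girsanov transformation of Dawson (1978) removes drifts bounded by a multiple of $\sigma$. It was used for the Wright--Fisher noise by Mueller, Mytnik and Ryzhik (2021). Duality applies to drifts of a suitable algebraic form, as in Shiga (1988) and Athreya and Tribe (2000). By allowing a dual particle to have infinitely many children, Barnes, Mytnik and Sun (2024) treated the Wright--Fisher noise with a class of drifts containing $z^q(1-z)$ for $0<q<1$ and $1_{(0,1]}(z)-z$. Mytnik and Weinberger (2025) treated the super-Brownian noise by adding jumps to the log-Laplace equation. Their class also contains drifts that are non-Lipschitz or discontinuous at zero. To our knowledge the question has remained open for both noises, even for general H\"older drifts of order less than $1/2$.

In this paper we prove that, for both noises, (\ref{1.1}) has a solution that is unique in law for \emph{every} admissible drift (Theorem~\ref{t6.1}). The drift may be the indicator of a Borel set, or may oscillate like $\sin(1/z)$ near the boundary.

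The method comes from Li (2014), who built on the stochastic flows of Dawson and Li (2012). There a family of continuous-state branching processes is driven by common time--space noises, a population of size $z$ using the part of the noise below level $z$. The increment between two members of the family is then a branching process with immigration, and the immigration is the difference of their growth terms. We apply this idea to two solutions $X$ and $Y$ of (\ref{1.1}). We construct a process $Z$ above both, so that $Z-X$ and $Z-Y$ are increments of this kind. If the drifts agree, immigration occurs only where $X\ne Y$, and at a bounded rate. On the other hand, a branching population created by a small amount of immigration occupies a set of small measure. The two facts together give a contraction, and no continuity of the drift is needed.

The estimate behind the second fact does not use duality. It applies whenever $\sigma(z)$ is at least of order $z^\gamma$ near the boundary with $\gamma<3/4$. For larger $\gamma$ on the half line it applies to drifts that are H\"older continuous of order $\alpha>4\gamma-3$. For $\sigma(z)=z^\gamma$ we show that uniqueness can fail when $\alpha<4\gamma-3$. The borderline case $\alpha=4\gamma-3$ is not decided here. The estimate is related to the compact support theorems of Mueller and Perkins (1992) and Shiga (1994), and it plays the part that coming down from infinity plays in Barnes, Mytnik and Sun (2024). Decompositions of solutions into nonnegative components were used to prove nonuniqueness by Mueller, Mytnik and Perkins (2014) and Chen (2015).

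Section~2 contains preliminary results on equations driven by a time--space noise. The estimate for increments is proved in Section~3 and the coupling is constructed in Section~4. In Section~5 we prove existence, and we reduce uniqueness to the case of a drift that is affine in $z$. Section~6 treats the two classical noises and Section~7 treats the power noises.

We write $\langle f,\phi\rangle=\int f\phi\,dx$, and $p_t$ and $P_t$ for the kernel and semigroup of $\frac12\partial_x^2$. Let $C_{\rm tem}$ be the space of continuous $f$ with $\sup_xe^{-\eps|x|}|f(x)|<\infty$ for all $\eps>0$, topologized by these norms. Let $\cC=C([0,\infty),C_{\rm tem})$. We abbreviate the field $b(t,x,X_t(x))$ to $b(X)$. The constant $C$ may change from line to line.

\section{Equations driven by a time--space noise}

Throughout, $I$ is $[0,\infty)$ or $[0,1]$, and $\sigma$ is a continuous function on $I$ that vanishes on $\partial I$. We assume that for some $c>0$ and $1/2\le\gamma<1$,
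\begin{equation}\label{2.1}
\begin{aligned}
&cz^\gamma\le\sigma(z)\le c^{-1}(1+z)&&\text{if }I=[0,\infty),\\
&c[z(1-z)]^\gamma\le\sigma(z)&&\text{if }I=[0,1].
\end{aligned}
\end{equation}
The initial value $X_0\in C_{\rm tem}$ is deterministic and $I$-valued. A \emph{solution} of (\ref{1.1}) is an adapted $I$-valued field with paths in $\cC$, on some filtered space carrying $W_0$, that satisfies the equation against test functions in $C_c^\infty(\R)$.

Let $W(ds,dx,du)$ be a white noise on $(0,\infty)\times\R^2$, and let $H=L^2(\R,du)$ have norm $|\cdot|$. Suppose that $F$ is a real predictable field and $G$ is an $H$-valued predictable field. We say an adapted process $V$ with paths in $\cC$ has \emph{characteristics} $(F,G)$ if, for $\phi\in C_c^\infty(\R)$,
\begin{equation}\label{2.2}
\begin{aligned}
\langle V_t,\phi\rangle={}&\langle V_0,\phi\rangle+\int_0^t\big[\langle V_s,\tfrac12\phi''\rangle+\langle F_s,\phi\rangle\big]ds\\
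&+\int_0^t\!\!\int\!\!\int\phi(x)G_s(x,u)W(ds,dx,du).
\end{aligned}
\end{equation}

We shall use some standard facts from Shiga (1994), whose proofs are not affected by the variable $u$. Consider the moment bound
\begin{equation}\label{2.3}
\sup_{t\le T}\sup_xe^{-\eps|x|}\E|V_t(x)|^p<\infty,\qquad T,\eps>0,\ p\ge1.
\end{equation}
Suppose that $V_0$ is deterministic, $F$ is bounded and $|G|\le C(1+|V|+|X|)$, where $X$ satisfies (\ref{2.3}). Then $V$ satisfies (\ref{2.3}), and (\ref{2.2}) is equivalent to its mild form. A family of such processes is tight in $\cC$ if the constants are uniform and the initial values lie in a compact set. The same holds for systems. Bounded coefficients that are Lipschitz in $V$ give a unique strong solution.

We now choose the way in which a population uses the noise. If $I=[0,\infty)$, let $\theta_1(z)=z$ and $\theta_2(z)=0$. If $I=[0,1]$, let $\theta_1(z)=z\wedge(2-2z)$ and $\theta_2(z)=\theta_1(1-z)$. By (\ref{2.1}) there is $c_0>0$ such that $\sigma_0^2:=\sigma^2-c_0^2(\theta_1^{2\gamma}+\theta_2^{2\gamma})\ge0$. Define a continuous map $g\colon I\to H$ by
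\[
g(z)=c_01_{(0,\,\theta_1(z)^{2\gamma}]}+c_01_{(-1-\theta_2(z)^{2\gamma},\,-1]}+\sigma_0(z)1_{(-1,0]}.
\]
Then $|g(z)|=\sigma(z)$. Since $|y^{2\gamma}-z^{2\gamma}|\ge|y-z|^{2\gamma}$ for $y,z\ge0$, we have
\begin{equation}\label{2.4}
|g(y)-g(z)|^2\ge c_0^2|y-z|^{2\gamma}.
\end{equation}
This holds for all $y,z$ if $I=[0,\infty)$. If $I=[0,1]$ it holds for $|y-z|\le1/3$, because both points then lie in $[0,2/3]$ or both lie in $[1/3,1]$. For the super-Brownian noise we may take $g(z)=1_{(0,z]}$, as in Li (2014).

An $I$-valued process with characteristics $(b(X),g(X))$ is a solution of (\ref{1.1}), and the converse holds on an extension of the probability space. To see this, put $e(z)=g(z)/\sigma(z)$, or a fixed unit vector if $\sigma(z)=0$. Given $W$, integration of $e(X)$ in the variable $u$ defines $W_0$. Given $W_0$, take an independent white noise $W'$ on $(0,\infty)\times\R^2$ and set
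\[
W(\psi)=\int(\psi,e(X))_H\,dW_0+\int\big[\psi-(\psi,e(X))_H\,e(X)\big]dW'.
\]
In both cases L\'evy's theorem shows that the result is a white noise.

\begin{prop}\label{t2.1}
Suppose that $V$ has characteristics $(F,G)$ and $V_0\ge0$. If $F\ge0$ and $G=0$ on the set $\{V<0\}$, then $V\ge0$ almost surely.
\end{prop}

\begin{proof}
Let $V^\delta(t,x)$ be the average of $V$ against a smooth probability kernel supported in the interior of the box $[t,t+\delta]\times[x-\delta,x+\delta]$. A stochastic integral vanishes almost surely on the event that its quadratic variation vanishes. Hence, almost surely,
\begin{equation}\label{2.5}
(\partial_t-\tfrac12\partial_x^2)V^\delta(t,x)\ge0\quad\text{whenever }V<0\text{ on the box}.
\end{equation}
This holds first for rational $(\delta,t,x)$, and then for rational $\delta$ and all $(t,x)$ by continuity.

Fix such a path and let $h(t,x)=\eps e^t\cosh x$. Suppose that $V+h$ is negative somewhere in $[0,T]\times\R$. For large $R$ it is negative somewhere in $[0,T]\times[-R,R]$ and positive on the parabolic boundary of this rectangle. For small $\delta$ the function $V^\delta+h$ therefore has a negative minimum over the rectangle at a point off that boundary. At this point $V^\delta<-\eps$, so $V<0$ on the box by uniform continuity. Then (\ref{2.5}) gives $(\partial_t-\frac12\partial_x^2)(V^\delta+h)\ge h/2>0$, which is impossible at such a minimum. Now let $\eps\to0$.
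\end{proof}

\begin{prop}\label{t2.2}
Let $X$ be a predictable field satisfying (\ref{2.3}). Let $F(t,x,\omega,v)\in\R^k$ and $G(t,x,\omega,v)\in H^k$ be predictable for each $v\in\R^k$ and continuous in $v$. Suppose that $F$ is bounded and $|G|\le C(1+|X_t(x)|+|v|)$. Then for any $V_0\in C_{\rm tem}^k$ there is an extension of the filtered space, on which $W$ is still a white noise, carrying a process $V$ with characteristics $(F(V),G(V))$.
\end{prop}

\begin{proof}
Mollify $F$ and $G$ in $v$, cut them off smoothly for $|v|\ge n$, and multiply them by $1_{\{|X|\le n\}}$. The resulting coefficients $F_n,G_n$ are bounded and Lipschitz in $v$. They satisfy the growth conditions uniformly in $n$, and converge to $F,G$ locally uniformly in $v$ for each $(t,x,\omega)$. The corresponding strong solutions $V^n$ satisfy (\ref{2.3}) uniformly and are tight.

By Jacod and M\'emin (1981), a subsequence of the measures $\PP(d\omega)\delta_{V^n(\omega)}$ on $\Omega\times\cC^k$ converges stably. This means that the integrals converge for every bounded function that is measurable in $\omega$ and continuous in the path. The limit has first marginal $\PP$. Give $\Omega\times\cC^k$ the product filtration and let $V$ be the second coordinate.

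Let $N_t(\phi)$ be the difference between the left-hand side of (\ref{2.2}) and the terms other than the stochastic integral, for one component of $V$. By dominated convergence we may replace $F_n(V^n),G_n(V^n)$ by $F(V^n),G(V^n)$ in the martingale identities for $V^n$, with an error tending to zero. These identities then pass to the limit by uniform integrability. They show that $W$ is a white noise in the new filtration, and that $N(\phi)$ is a martingale with bracket $\int_0^t\langle|G_s(V)|^2,\phi^2\rangle ds$. They also show that its bracket with $W(\psi)$ is the integral of $\phi\,(G(V),\psi)_H$. Hence the difference between $N(\phi)$ and the stochastic integral of $\phi G(V)$ has zero bracket.
\end{proof}

Let $\pi$ be the projection of $\R$ onto $I$. If an admissible drift $b$ is continuous in $z$, we may apply Proposition~\ref{t2.2} to the coefficients $b(t,x,\pi v)$ and $g(\pi v)$. Proposition~\ref{t2.1}, applied to $V$ and to $1-V$ when $I=[0,1]$, shows that $V$ is $I$-valued. Thus (\ref{1.1}) has a solution in this case.

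\section{The support of an increment}

In Sections 3--5 we fix an exponent $\alpha\in[0,1]$ such that
\begin{equation}\label{3.1}
\alpha>4\gamma-3,\qquad\text{and}\qquad\alpha=0\ \text{ when }I=[0,1].
\end{equation}
Let $\varrho(z)=(|z|\wedge1)^\alpha$ for $z\neq0$ and $\varrho(0)=0$. This function is subadditive and $\varrho(z)\ge|z|\wedge1$. For $\alpha=0$ it is the indicator of $\{z\ne0\}$.

Let $w(x)=1/\cosh x$, so that $w''\le w$ and $w(x+y)\le e^{|y|}w(x)$. For a random field $f$ and $\lambda\ge1$ put
\[
\|f\|=\|f\|_\lambda=\E\int_0^\infty e^{-\lambda t}dt\int_\R|f_t(x)|w(x)\,dx.
\]

\begin{theorem}\label{t3.1}
Suppose that $D\ge0$ has characteristics $(f,G)$, where $D_0=0$, $|f|\le2M$, and $Q:=|G|^2$ satisfies (\ref{2.3}). Assume that
\begin{equation}\label{3.2}
\begin{aligned}
&c_0^2D^{2\gamma}\le Q&&\text{if }I=[0,\infty),\\
&D\le1,\quad c_0^2D^{2\gamma}1_{\{D\le1/3\}}\le Q\le C_01_{\{D>0\}}&&\text{if }I=[0,1].
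\end{aligned}
\end{equation}
Then for each $\eps>0$ there is $\lambda\ge1$, depending only on $\eps,\alpha,\gamma,c_0,C_0$ and $M$, such that
\[
\|\varrho(D)\|_\lambda\le\eps\|f\|_\lambda.
\]
\end{theorem}

\begin{proof}
By (\ref{3.1}) we have $2\gamma-1-\alpha<2-2\gamma$. So we can choose $\beta>1$ with
\[
\kappa_0:=\beta(2-2\gamma)-1>0,\qquad\kappa:=1-\beta(2\gamma-1-\alpha)>0.
\]
For $n\ge3$ let $r_n=2^{-n}$, $\ell_n=r_n^\beta$ and $k_n(x)=(2r_n)^{-1}e^{-|x|/r_n}$. Define
\[
U_n=k_n*D,\qquad v_n=U_n/\ell_n,\qquad J_n=\|(v_n\wedge1)^{2\gamma}\|,
\]
where the convolution is in space. The kernels satisfy
\begin{equation}\label{3.3}
|\partial_xU_n|\le U_n/r_n,\qquad k_n^2=k_{n+1}/(4r_n),\qquad k_n*w\le2w.
\end{equation}
The constants below do not depend on $n$, $m$ or $\lambda$. We proceed in four steps.

\emph{Step} 1. Take $w$ as the test function in (\ref{2.2}). Since $D\ge0$ and $D_0=0$, we obtain $(\lambda-\frac12)\|D\|\le\|f\|$. As $2\gamma\ge1$, it follows that
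\begin{equation}\label{3.4}
J_m\le\|v_m\|\le4\lambda^{-1}\ell_m^{-1}\|f\|,\qquad m\ge3.
\end{equation}
Considering the cases $v_n>1$ and $v_n\le1$ separately, we also get
\begin{equation}\label{3.5}
J_{n+1}\le J_n+K_n,\qquad K_n:=\|1_{\{v_n\le1\}}v_{n+1}^{2\gamma}\|.
\end{equation}

\emph{Step} 2. We estimate $K_n$ by It\^o's formula. Choose a smooth $\varphi$ on $[0,\infty)$ such that $\varphi(0)=0$, $\varphi'=0$ on $[2,\infty)$ and $1_{[0,1]}\le-\varphi''\le1_{[0,2]}$. Then $\varphi\ge0$ and $0\le\varphi'\le2$.

Since $D$ is continuous, $U_n$ is twice continuously differentiable in $x$, and we may use $k_n(x-\cdot)$ as a test function in (\ref{2.2}) by approximation. Thus $U_n(\cdot,x)$ is a semimartingale with drift $\frac12\partial_x^2U_n+k_n*f$. Its martingale part is square integrable, with bracket density $k_n^2*Q=(4r_n)^{-1}k_{n+1}*Q$. Apply It\^o's formula to $e^{-\lambda t}\ell_n\varphi(v_n)$, take expectations and integrate against $w$. The result is nonnegative, so for every $T>0$,
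\begin{align*}
0\le\E\int_0^Te^{-\lambda t}dt\int w\Big[&-\lambda\ell_n\varphi(v_n)+\varphi'(v_n)\big(\tfrac12\partial_x^2U_n+k_n*f\big)\\
&+\frac{\varphi''(v_n)}{8r_n\ell_n}\,k_{n+1}*Q\Big]dx.
\end{align*}
Integration by parts and (\ref{3.3}) give
\begin{align*}
\int w\varphi'(v_n)\partial_x^2U_n\,dx&=\int w''\ell_n\varphi(v_n)\,dx-\int w\ell_n^{-1}\varphi''(v_n)(\partial_xU_n)^2dx\\
&\le\int w\ell_n\varphi(v_n)\,dx+4\ell_nr_n^{-2}\int w\,(v_n\wedge1)^{2\gamma}dx.
\end{align*}
Here we used $v^21_{\{v\le2\}}\le4(v\wedge1)^{2\gamma}$. Letting $T\to\infty$, we obtain
\begin{equation}\label{3.6}
\|1_{\{v_n\le1\}}\,k_{n+1}*Q\|\le16\ell_n^2r_n^{-1}J_n+32r_n\ell_n\|f\|.
\end{equation}

Put $R_n=0$ if $I=[0,\infty)$, and $R_n=\|1_{\{v_n\le1\}}\,k_{n+1}*1_{\{D>1/3\}}\|$ if $I=[0,1]$. Jensen's inequality gives $k_{n+1}*D^{2\gamma}\ge\ell_{n+1}^{2\gamma}v_{n+1}^{2\gamma}$. By (\ref{3.2}), the left-hand side of (\ref{3.6}) is therefore at least $c_0^2(\ell_{n+1}^{2\gamma}K_n-R_n)$. Hence
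\[
K_n\le C\big(r_n^{\kappa_0}J_n+r_n^\kappa\ell_n^{-\alpha}\|f\|+\ell_n^{-2\gamma}R_n\big).
\]
Since $\sum r_n^{\kappa_0}<\infty$, we can iterate (\ref{3.5}) to get
\begin{equation}\label{3.7}
J_n\le CJ_m+C\sum_{j=m}^{n-1}\big(r_j^\kappa\ell_j^{-\alpha}\|f\|+\ell_j^{-2\gamma}R_j\big),\qquad n>m\ge3.
\end{equation}

\emph{Step} 3. Suppose that $I=[0,1]$. We claim that
\begin{equation}\label{3.8}
\ell_n^{-2\gamma}R_n\le Cr_nS,\qquad S:=\|1_{\{D>0\}}\|+\|f\|.
\end{equation}
Write the equation for $D$ in mild form with the kernel $e^{-s}p_s$, so that the drift becomes $f+D$. For $h\in\R$ let $\Delta_s(y)=e^{-s}[p_s(y+h)-p_s(y)]$. Elementary calculations give
\[
\int_0^\infty\!\!\int(|\Delta|+\Delta^2)\,dy\,ds\le C|h|,\qquad\int_0^\infty\!\!\int(|\Delta|+\Delta^2)e^{|y|}\,dy\,ds\le Ce^{|h|}.
\]
For $p>2$ we have $Q^{p/2}+|f+D|^p\le C(1_{\{D>0\}}+|f|)$. The inequalities of Burkholder and H\"older then bound $\E|D_t(x+h)-D_t(x)|^p$ by
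\[
C\int_0^t\!\!\int\big(|h|^{p/2-1}\Delta^2+|h|^{p-1}|\Delta|\big)_{t-s}(x-y)\,\E\big[1_{\{D_s(y)>0\}}+|f_s(y)|\big]dy\,ds.
\]
Integrating against $e^{-\lambda t}w(x)$, we find
\[
\big\|\,|D(\cdot+h)-D|^p\big\|\le C|h|^{p/2-1}e^{2|h|}S.
\]
If $v_n(x)\le1$ and $D(x+y)>1/3$, then $D(x+y)-U_n(x)>1/6$, because $\ell_n\le1/8$. By Jensen's inequality,
\[
R_n\le6^p\int\!\!\int k_{n+1}(y)k_n(z)\big\|\,|D(\cdot+y)-D(\cdot+z)|^p\big\|\,dy\,dz\le Cr_n^{p/2-1}S.
\]
Choosing $p\ge4+4\gamma\beta$ gives (\ref{3.8}).

\emph{Step} 4. By continuity, $v_n\to\infty$ at every point where $D>0$. If $\alpha=0$, Fatou's lemma gives $\|\varrho(D)\|\le\liminf_nJ_n$. Then (\ref{3.4}), (\ref{3.7}) and (\ref{3.8}) imply
\begin{equation}\label{3.9}
\|\varrho(D)\|\le C(\lambda^{-1}\ell_m^{-1}+r_m^\kappa+r_m)\|f\|+Cr_m\|\varrho(D)\|.
\end{equation}

Now suppose that $\alpha>0$, so that $I=[0,\infty)$. The set $\{D>0\}$ is covered by $\{v_m>1\}$ and the sets $\{v_{n-1}\le1<v_n\}$ for $n>m$. Fix $t$ and $\omega$, and let $\Lambda$ be a dyadic interval of length $r_n$ that meets $\{v_{n-1}\le1<v_n\}$. The average of $D$ over $\Lambda$ is at most $4e^{1/2}\ell_{n-1}$. Moreover $v_n\ge e^{-1}$ on $\Lambda$ by (\ref{3.3}). Jensen's inequality gives
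\[
\int_\Lambda wD^\alpha dx\le C\ell_n^\alpha\int_\Lambda w\,(v_n\wedge1)^{2\gamma}dx.
\]
Summing over these intervals and using (\ref{3.7}), we get
\[
\|\varrho(D)\|\le J_m+C\sum_{n>m}\ell_n^\alpha J_n\le CJ_m+Cr_m^\kappa\|f\|.
\]
So (\ref{3.9}) holds in this case too. Since $\|\varrho(D)\|$ is finite, the theorem follows by choosing first $m$ and then $\lambda$ large.
\end{proof}

\section{Coupling of solutions with different drifts}

Let $\cB_M$ be the set of admissible drifts with $|b|\le M$. When $\alpha>0$ we also require that $|b(t,x,y)-b(t,x,z)|\le M|y-z|^\alpha$. In either case,
\begin{equation}\label{4.1}
|b(t,x,y)-b(t,x,z)|\le2M\varrho(y-z).
\end{equation}
We call a drift \emph{regular} if it is Lipschitz in $z$, uniformly in $(t,x)$, and vanishes when $t+|x|$ is large. The point of the next theorem is that $\lambda$ does not depend on the Lipschitz constant.

\begin{theorem}\label{t4.1}
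For any $M,\eps>0$ there is $\lambda\ge1$ with the following property. Let $a,b\in\cB_M$, where $b$ is regular, and let $X$ be any solution of (\ref{1.1}) with drift $a$. Then an extension of the probability space carries a solution $Y$ with drift $b$ and the same initial value such that
\begin{equation}\label{4.2}
\|\varrho(X-Y)\|_\lambda\le\eps\|a(X)-b(X)\|_\lambda.
\end{equation}
\end{theorem}

\begin{proof}
We may assume that $X$ has characteristics $(A,g(X))$, where $A=a(X)$. Let $L$ be a Lipschitz constant for $b$.

\emph{Step} 1. We define an equation for a pair $(Z,Y)$. Put
\[
B=b(\pi Y),\qquad Z'=\pi(Z\vee X),\qquad Y'=(\pi Y)\wedge Z'.
\]
If $I=[0,\infty)$, let $\Gamma=A\vee B$. If $I=[0,1]$, let
\[
\Gamma=\Big[A-A^+\Big(\frac{(Z-X)^+}{1-X}\wedge1\Big)\Big]\vee\Big[B-\big(B^+\wedge L(Z-Y)^+\big)\Big].
\]
Where $X=1$ we have $A^+=0$, and the first bracket is understood to be $A$. In both cases $|\Gamma|\le M$, and
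\begin{equation}\label{4.3}
\Gamma\ge A\ \text{ if }Z\le X,\qquad\Gamma\ge B\ \text{ if }Z\le Y.
\end{equation}
When $I=[0,1]$ we also have
\begin{equation}\label{4.4}
\Gamma\le0\ \text{ if }Z\ge1.
\end{equation}
Indeed, the first bracket is then $A-A^+$. The second is $B-B^+$, since (\ref{1.2}) gives $B^+\le L(1-Y)^+\le L(Z-Y)^+$.

For fixed $(t,x,\omega)$ all these quantities are continuous in $(Z,Y)$. By Proposition~\ref{t2.2} there are processes $Z$ and $Y$, both starting from $X_0$, with characteristics $(\Gamma,g(Z'))$ and $(B,g(Y'))$.

\emph{Step} 2. We show that the truncations have no effect, by repeated use of Proposition~\ref{t2.1}. On $\{Z<X\}$ we have $Z'=X$ and $\Gamma\ge A$, so $Z\ge X$. If $I=[0,1]$, on $\{Z>1\}$ we have $g(Z')=0$ and $\Gamma\le0$, so $Z\le1$. Thus $Z'=Z$. On $\{Y<0\}$ we have $g(Y')=0$ and $B\ge0$, so $Y\ge0$. On $\{Y>Z\}$ we have $Y'=Z$ and $\Gamma\ge B$, so $Y\le Z$. Thus $Y'=Y$, and $Y$ is a solution of (\ref{1.1}) with drift $b$.

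\emph{Step} 3. The increments $D^1=Z-X$ and $D^2=Z-Y$ are nonnegative and start from zero. Their drifts are $f^1=\Gamma-A$ and $f^2=\Gamma-B$, and their noise coefficients are $g(Z)-g(X)$ and $g(Z)-g(Y)$. By (\ref{2.4}), both satisfy the assumptions of Theorem~\ref{t3.1}. We claim that
\begin{equation}\label{4.5}
|f^1|+|f^2|\le|a(X)-b(X)|+4M\big[\varrho(D^1)+\varrho(D^2)\big].
\end{equation}
If $I=[0,\infty)$, the left-hand side equals $|A-B|$, and (\ref{4.5}) follows from (\ref{4.1}). If $I=[0,1]$, it equals $|a(X)-b(X)|$ where $D^1=D^2=0$. Elsewhere it is at most $4M$, while $\varrho(D^1)+\varrho(D^2)\ge1$.

Apply Theorem~\ref{t3.1} with $\eps'=(\eps/2)\wedge(8M)^{-1}$. For $\Sigma=\|\varrho(D^1)\|+\|\varrho(D^2)\|<\infty$ we get
\[
\Sigma\le\eps'\|a(X)-b(X)\|+\Sigma/2.
\]
Since $X-Y=D^2-D^1$ and $\varrho$ is subadditive, this gives (\ref{4.2}).
\end{proof}

\section{Existence and uniqueness in law}

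We first approximate a drift by regular ones. The approximation is made with respect to an arbitrary finite measure, so no information on the distribution of $X_t(x)$ will be needed.

\begin{prop}\label{t5.1}
Let $b\in\cB_M$, let $\nu$ be a finite measure on $[0,\infty)\times\R\times I$, and let $\eta>0$. There are $R>0$ and a regular $b'\in\cB_{3M}$ such that $\int|b-b'|d\nu<\eta$. Moreover $b'=0$ for $t+|x|>R$, and $b'=b$ for $t+|x|\le R$ and $z\in\partial I$.
\end{prop}

\begin{proof}
It suffices to find a function without the cutoff in $(t,x)$, and then to multiply it by $1_{\{t+|x|\le R\}}$ with $R$ large. If $\alpha>0$, interpolate $b(t,x,\cdot)$ linearly between the points of $\delta\mathbb Z\cap I$. The uniform error is at most $M\delta^\alpha$, and the H\"older constant is at most $3M$.

If $\alpha=0$, choose a Lipschitz function $b''$ with $|b''|\le M$ that is close to $b$ in $L^1(\nu)$. Let $z_*$ be the endpoint of $I$ nearest to $z$, and let $\chi(z)=1\wedge(|z-z_*|/\delta)$ with $\delta<1/2$. The function $\chi b''+(1-\chi)b(t,x,z_*)$ is Lipschitz in $z$ and equals $b$ on $\partial I$. It tends to $b''$ in the interior of $I$ as $\delta\to0$.
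\end{proof}

For paths $\xi,\xi'\in\cC$ define
\[
d(\xi,\xi')=\int_0^\infty e^{-\lambda t}dt\int\big(|\xi_t(x)-\xi'_t(x)|\wedge1\big)w(x)\,dx.
\]
This is a bounded continuous metric on the Polish space $\cC$. It generates the Borel $\sigma$-algebra, and it gives the original topology on compact sets. Let $\mathcal W$ be the associated Wasserstein distance between laws on $\cC$.

\begin{theorem}\label{t5.2}
Assume (\ref{2.1}) and (\ref{3.1}). Then (\ref{1.1}) has a solution for every $b\in\cB_M$.
\end{theorem}

\begin{proof}
Take $\lambda$ from Theorem~\ref{t4.1} for the class $\cB_{3M}$ and $\eps=(16M)^{-1}$. Let $X^0$ be a solution with drift $b^0=0$. Suppose that $X^k$ is a solution with a regular drift $b^k\in\cB_{3M}$, and put $\eta_k=\|b(X^k)-b^k(X^k)\|$.

Apply Proposition~\ref{t5.1} to the weighted occupation measure of $X^k$. It gives a regular $b^{k+1}\in\cB_{3M}$ with $\|b(X^k)-b^{k+1}(X^k)\|\le2^{-k}$. Theorem~\ref{t4.1} then gives a solution $X^{k+1}$ with drift $b^{k+1}$ such that
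\[
\delta_k:=\|\varrho(X^{k+1}-X^k)\|\le\eps(\eta_k+2^{-k}).
\]
Using (\ref{4.1}) for $b$ and for $b^{k+1}$, we obtain
\[
\eta_{k+1}\le2^{-k}+8M\delta_k\le\tfrac12\eta_k+2^{1-k}.
\]
Thus $\sum\eta_k$ and $\sum\delta_k$ are finite.

Glue the laws of the pairs $(X^k,X^{k+1})$ to put the whole sequence on one probability space. It is Cauchy in probability for $d$ and tight in $\cC$. Hence it converges in probability in $\cC$ to an $I$-valued process $X$. If $\alpha=0$, the Borel--Cantelli lemma shows that for almost every $(\omega,t,x)$ we have $X^k_t(x)=X_t(x)$ for all large $k$. If $\alpha>0$, the drift $b$ is continuous in $z$. In both cases $\|b(X^k)-b(X)\|\to0$, and so $\|b^k(X^k)-b(X)\|\to0$.

By the uniform bounds (\ref{2.3}) we can pass to the limit in the martingale problems for $X^k$. For $\phi\in C_c^\infty(\R)$, the process
\[
\langle X_t-X_0,\phi\rangle-\int_0^t\big[\langle X_s,\tfrac12\phi''\rangle+\langle b(X)_s,\phi\rangle\big]ds
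\]
is therefore a martingale with bracket $\int_0^t\langle\sigma(X_s)^2,\phi^2\rangle ds$. The usual representation of martingale measures gives $W_0$ on an extension; see Konno and Shiga (1988).
\end{proof}

For an admissible $b$ and $R>0$ we define the \emph{boundary drift} by
\begin{equation}\label{5.1}
b_R(t,x,z)=1_{\{t+|x|\le R\}}\times\begin{cases}b(t,x,0),&I=[0,\infty),\\(1-z)b(t,x,0)+zb(t,x,1),&I=[0,1].\end{cases}
\end{equation}
It is affine in $z$, and it is zero if $b$ vanishes on $\partial I$.

\begin{theorem}\label{t5.3}
Assume (\ref{2.1}) and (\ref{3.1}), and let $b\in\cB_M$. Suppose that uniqueness in law from $X_0$ holds for the drift $b_R$, for every $R>0$. Then it holds for the drift $b$.

More generally, there is $\lambda$, depending only on $M$, $\sigma$, $\gamma$ and $\alpha$, with the following property. If $X$ and $X'$ are solutions from $X_0$ with drifts $a\in\cB_M$ and $b$, then
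\begin{equation}\label{5.2}
\mathcal W(\mathrm{Law}\,X,\mathrm{Law}\,X')\le\|a(X)-b(X)\|_\lambda.
\end{equation}
\end{theorem}

\begin{proof}
Take $\lambda$ from Theorem~\ref{t4.1} for the class $\cB_{3M}$ and $\eps=1$. Apply Proposition~\ref{t5.1} to the sum of the weighted occupation measures of $X$ and $X'$. We obtain $R$ and $b'$ with
\[
\|b(X)-b'(X)\|+\|b(X')-b'(X')\|<\eta.
\]

Uniqueness in law holds for the drift $b'$. Indeed, $b'-b_R$ is bounded and Lipschitz in $z$, and it vanishes on $\partial I$. By (\ref{2.1}) we can write $b'-b_R=h\sigma$, where $h$ is bounded and vanishes when $\sigma=0$ or $t+|x|>R$. Girsanov's theorem turns a solution $Y$ with drift $b'$ into a solution with drift $b_R$. The density is the exponential of an integral against the martingale measure $\sigma(Y)dW_0$, and this measure is determined by the path of $Y$. So the law of $Y$ is unique. Call it $\mu$.

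Now apply Theorem~\ref{t4.1} to $X$ and to $X'$, with the regular drift $b'$. Since $|z|\wedge1\le\varrho(z)$, we get
\[
\mathcal W(\mathrm{Law}\,X,\mu)+\mathcal W(\mathrm{Law}\,X',\mu)\le\|a(X)-b(X)\|+\eta.
\]
Letting $\eta\to0$ proves (\ref{5.2}). Uniqueness is the case $a=b$.
\end{proof}

\section{The super-Brownian and Wright--Fisher noises}

We can now answer the question raised in the introduction.

\begin{theorem}\label{t6.1}
Let $\sigma(z)=\sqrt z$ on $I=[0,\infty)$, or $\sigma(z)=\sqrt{z(1-z)}$ on $I=[0,1]$. Let $b$ be any bounded Borel function on $[0,\infty)\times\R\times I$ satisfying (\ref{1.2}). Then for every $I$-valued $X_0\in C_{\rm tem}$, equation (\ref{1.1}) has a solution, and its law is unique.
\end{theorem}

\begin{proof}
Conditions (\ref{2.1}) and (\ref{3.1}) hold with $\gamma=1/2$ and $\alpha=0$. By Theorems~\ref{t5.2} and~\ref{t5.3}, it remains to check uniqueness for the drifts (\ref{5.1}). This is classical, and we recall the arguments.

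Suppose that $\sigma(z)=\sqrt z$, so that $b_R$ does not depend on $z$. For nonnegative $\phi\in C_c^\infty(\R)$, let $V_t\phi$ solve $\partial_tV=\frac12\partial_x^2V-\frac12V^2$ with initial value $\phi$. Then $0\le V_t\phi\le P_t\phi$. It\^o's formula gives, for $r\le t$,
\[
\E\big[e^{-\langle X_t,\phi\rangle}\,\big|\,\mathcal F_r\big]=\exp\Big\{-\langle X_r,V_{t-r}\phi\rangle-\int_r^t\langle b_R(s,\cdot),V_{t-s}\phi\rangle ds\Big\}.
\]
This determines the finite-dimensional distributions.

Suppose that $\sigma(z)^2=z(1-z)$. Fix $r\ge0$ and a monomial $\zeta$ in finitely many values of $X$ at times up to $r$. For $t\ge r$ consider the moments $\E[\zeta X_t(x_1)\cdots X_t(x_n)]$. Apply It\^o's formula to $s\mapsto\prod_iP_{t-s}X_s(x_i)$ on $[r,t]$. Since $b_R$ has degree one and $\sigma^2$ has degree two, only moments of order at most $n$ appear. We also have
\[
\int p_{t-s}(x_i-y)p_{t-s}(x_j-y)\,dy\le(t-s)^{-1/2}.
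\]
Let $d_n(t)$ be the supremum of the differences between these moments for two solutions, over all points and all orders up to $n$. If $d_n(r)=0$, then
\[
d_n(t)\le C_n\int_r^t\big[1+(t-s)^{-1/2}\big]d_n(s)\,ds,
\]
and so $d_n(t)=0$. By induction on the number of times, all mixed moments of the two solutions agree. These moments determine the law, since $X$ is bounded.
\end{proof}

By (\ref{5.2}), the law in Theorem~\ref{t6.1} depends continuously on the drift under bounded pointwise convergence.

Theorem~\ref{t5.3} also applies to density-dependent branching. Let $\sigma(z)^2=zh(z)$ on $[0,\infty)$, where $h$ is continuous and lies between two positive constants. Let $X_0$ be bounded and integrable. Li, Xiong and Yang (2026, Theorem 1.2) proved uniqueness in law for this equation without drift. Hence existence and uniqueness in law hold for every bounded Borel drift with $b(t,x,0)=0$.

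\section{The power noises}

In this section $I=[0,\infty)$ and $\sigma(z)=z^\gamma$, where $1/2<\gamma<1$. We use two published results.

Mytnik (1998) proved uniqueness in law for the equation without drift, among nonnegative rapidly decreasing solutions. Solutions of that equation with compactly supported initial values belong to this class; see Shiga (1994). For $\gamma>3/4$, Mytnik and Perkins (2011) proved pathwise uniqueness, and hence uniqueness in law, for solutions in $\cC$ when the drift is Lipschitz in $z$ and has linear growth.

\begin{theorem}\label{t7.1}
Let $b$ be admissible. Equation (\ref{1.1}) has a solution, which is unique in law, in each of the following cases:
\begin{enumerate}
\item[(i)] $\gamma<3/4$, $b(t,x,0)=0$, and $X_0$ has compact support;
\item[(ii)] $\gamma=3/4$, $b(t,x,0)=0$, $X_0$ has compact support, and $b$ is uniformly H\"older continuous in $z$ of some positive order;
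\item[(iii)] $\gamma>3/4$, and $b$ is uniformly H\"older continuous in $z$ of some order $\alpha>4\gamma-3$.
\end{enumerate}
\end{theorem}

\begin{proof}
In each case $b\in\cB_M$ for some $M$ and some $\alpha$ satisfying (\ref{3.1}). In (i) and (ii) the boundary drifts vanish. In (iii) they do not depend on $z$. The result follows from Theorems~\ref{t5.2} and~\ref{t5.3} and the two results just quoted.
\end{proof}

The last theorem shows that the exponent $4\gamma-3$ cannot be lowered. In particular, no uniqueness theorem for all admissible drifts is possible when $\gamma>3/4$.

\begin{theorem}\label{t7.2}
Let $3/4<\gamma<1$, $0<\alpha<4\gamma-3$ and $b(z)=(z\wedge1)^\alpha$. Then (\ref{1.1}) with $X_0=0$ has a solution that is not identically zero. Thus uniqueness in law fails.
\end{theorem}

\begin{proof}
Let $\theta=1/(1-\alpha)$ and $\eta=1/4-\theta(1-\gamma)$. The assumption on $\alpha$ means that $\eta>0$. For $0<\delta<1$ put $\psi(t)=\delta t^\theta$. Then
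\[
\int_0^t\psi(s)^\alpha ds=K\psi(t),\qquad K=\delta^{\alpha-1}/\theta.
\]
Fix $\delta$ so small that $K>1$ and $q:=K\theta/[(K-1)(\theta+\eta)]<1$.

For $0<\tau<1$ let $X$ be a solution started at time $\tau$ from the constant $K\psi(\tau)\le\tau^\theta$. It exists by the remark after Proposition~\ref{t2.2}. The constants below do not depend on $\tau$. For $\tau\le t\le1$, let $y(t)$ be the supremum of $(\E X_s(x)^2)^{1/2}$ over $\tau\le s\le t$ and $x\in\R$. It is finite because the initial value is bounded. The mild form and Jensen's inequality give
\[
y(t)\le t^\theta+t\,y(t)^\alpha+Ct^{1/4}y(t)^\gamma.
\]
Since $\eta>0$, this implies $y(t)\le Ct^\theta$. The stochastic convolution $N$ in the mild form therefore satisfies
\[
\E|N_t(x)|\le Ct^{1/4+\theta\gamma}=Ct^{\theta+\eta}.
\]

Let $\rho(t)=\sup_x\PP\{X_t(x)<\psi(t)\}$. Since $b(X_s)\ge\psi(s)^\alpha1_{\{X_s\ge\psi(s)\}}$, we have
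\[
X_t(x)\ge K\psi(t)-\int_\tau^t\psi(s)^\alpha P_{t-s}1_{\{X_s<\psi(s)\}}(x)\,ds+N_t(x).
\]
By Markov's inequality,
\[
(K-1)\psi(t)\rho(t)\le\int_\tau^t\psi(s)^\alpha\rho(s)\,ds+Ct^{\theta+\eta}.
\]
The finite number $\Lambda=\sup_{\tau\le t\le1}t^{-\eta}\rho(t)$ thus satisfies $\Lambda\le q\Lambda+C$. Hence $\rho(t)\le Ct^\eta$, and there is $t_0>0$ such that
\[
\PP\{X_{t_0}(0)\ge\psi(t_0)\}\ge1/2\qquad\text{for all }\tau<t_0.
\]
Shift the initial time to zero and let $\tau\to0$. The laws are tight in $\cC$ and the coefficients are continuous, so any limit point is a solution with initial value zero. It satisfies the last inequality by the portmanteau theorem.
\end{proof}

\section*{References}
\begingroup\small\parindent=0pt\parskip=3pt

Athreya, S. and Tribe, R. (2000). Uniqueness for a class of one-dimensional stochastic PDEs using moment duality. \emph{Ann. Probab.} \textbf{28} 1711--1734.

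Bally, V., Gy\"ongy, I. and Pardoux, \'E. (1994). White noise driven parabolic SPDEs with measurable drift. \emph{J. Funct. Anal.} \textbf{120} 484--510.

Barnes, C., Mytnik, L. and Sun, Z. (2024). Wright--Fisher stochastic heat equations with irregular drifts. arXiv preprint.

Chen, Y.-T. (2015). Pathwise nonuniqueness for the SPDEs of some super-Brownian motions with immigration. \emph{Ann. Probab.} \textbf{43} 3359--3467.

Dawson, D. A. (1978). Geostochastic calculus. \emph{Canad. J. Statist.} \textbf{6} 143--168.

Dawson, D. A. and Li, Z. (2012). Stochastic equations, flows and measure-valued processes. \emph{Ann. Probab.} \textbf{40} 813--857.

Gy\"ongy, I. and Pardoux, \'E. (1993). On the regularization effect of space--time white noise on quasi-linear parabolic partial differential equations. \emph{Probab. Theory Related Fields} \textbf{97} 211--229.

Jacod, J. and M\'emin, J. (1981). Sur un type de convergence interm\'ediaire entre la convergence en loi et la convergence en probabilit\'e. \emph{S\'eminaire de Probabilit\'es XV. Lecture Notes in Math.} \textbf{850} 529--546.

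Konno, N. and Shiga, T. (1988). Stochastic partial differential equations for some measure-valued diffusions. \emph{Probab. Theory Related Fields} \textbf{79} 201--225.

Li, P.-S., Xiong, J. and Yang, X. (2026). Well-posedness and particle approximation for a stochastic heat equation with density-dependent branching noise. arXiv:2612.06210.

Li, Z. (2014). Path-valued branching processes and nonlocal branching superprocesses. \emph{Ann. Probab.} \textbf{42} 41--79.

Mueller, C., Mytnik, L. and Perkins, E. (2014). Nonuniqueness for a parabolic SPDE with $\frac34-\eps$-H\"older diffusion coefficients. \emph{Ann. Probab.} \textbf{42} 2032--2112.

Mueller, C., Mytnik, L. and Ryzhik, L. (2021). The speed of a random front for stochastic reaction--diffusion equations with strong noise. \emph{Comm. Math. Phys.} \textbf{384} 699--732.

Mueller, C. and Perkins, E. (1992). The compact support property for solutions to the heat equation with noise. \emph{Probab. Theory Related Fields} \textbf{93} 325--358.

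Mytnik, L. (1998). Weak uniqueness for the heat equation with noise. \emph{Ann. Probab.} \textbf{26} 968--984.

Mytnik, L. and Perkins, E. (2011). Pathwise uniqueness for stochastic heat equations with H\"older continuous coefficients: the white noise case. \emph{Probab. Theory Related Fields} \textbf{149} 1--96.

Mytnik, L. and Weinberger, J. (2025). Weak existence and uniqueness for super-Brownian motion with irregular drift. arXiv:2509.10984.

Pathwise nonuniqueness among nonnegative solutions to the density SPDE of super-Brownian motion (2026). Preprint, arXiv:2612.17220.

Reimers, M. (1989). One dimensional stochastic partial differential equations and the branching measure diffusion. \emph{Probab. Theory Related Fields} \textbf{81} 319--340.

Shiga, T. (1988). Stepping stone models in population genetics and population dynamics. In \emph{Stochastic Processes in Physics and Engineering} 345--355. Reidel, Dordrecht.

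Shiga, T. (1994). Two contrasting properties of solutions for one-dimensional stochastic partial differential equations. \emph{Canad. J. Math.} \textbf{46} 415--437.

\endgroup
\end{document}
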